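\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\br}{\bar\rho}
\newcommand{\bh}{\bar h}
\newcommand{\bP}{\bar P}
\newcommand{\bo}{\bar\omega}
\newcommand{\bPhi}{\bar\Phi}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\V}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\newenvironment{claim}[1]{\par\medskip{\bf #1}\ \ \em}{\par\medskip}
\newenvironment{pf}{\par{\em Proof}:\ \ }{\quad$\Box$\par\medskip}

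\begin{document}

\title{Asymptotic Stability of Rotating Viscous Gaseous Stars\\
and Tidal Locking of Binary Stars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the vacuum free boundary problem of the compressible
Navier--Stokes--Poisson system near a uniformly rotating single or binary star.
We prove that the classical condition of secular stability, namely positivity of
the second variation of the energy at fixed angular momentum, implies global
existence and nonlinear asymptotic stability. The angular velocity need not be
small, and no symmetry is imposed on the star or on the perturbation. For
adiabatic exponents in $(4/3,2)$ we verify the condition for widely separated
binaries with arbitrary masses. Every solution starting near such a binary
becomes tidally locked: the orbit becomes circular, and both spins become aligned
and synchronous with it.
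\end{abstract}

\section{Introduction}

A viscous self-gravitating gas surrounded by vacuum is described by the following
free boundary problem:
\begin{align}
 \partial_t\rho+\dv(\rho u)&=0 &&\mbox{in }\Omega(t),\tag{1.1}\\
 \rho(\partial_tu+u\cdot\nabla u)+\nabla\rho^\gamma+\rho\nabla\Phi[\rho]
 &=\dv S(\nabla u)&&\mbox{in }\Omega(t),\tag{1.2}\\
 \rho=0,\qquad S(\nabla u)\mathbf n&=0&&\mbox{on }\partial\Omega(t),\tag{1.3}\\
 V_n&=u\cdot\mathbf n&&\mbox{on }\partial\Omega(t),\tag{1.4}\\
 (\rho,u)&=(\rho_0,u_0)&&\mbox{at }t=0.\tag{1.5}
\end{align}
Here $\rho$ is the density, $u$ is the velocity, and $\gamma>1$ is the adiabatic
exponent. The gas occupies $\Omega(t)=\{\rho(t)>0\}\subset\mathbb R^3$, whose
boundary has unit normal $\mathbf n$ and normal velocity $V_n$. The gravitational
potential and the viscous stress are
\[
 \Phi[\rho](x)=-\int\frac{\rho(x')}{|x-x'|}\,dx',\qquad
 S(M)=\mu\Big(M+M^T-\frac23({\rm tr}M){\rm I}\Big)+\lambda({\rm tr}M){\rm I},
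 \tag{1.6}
\]
with constants $\mu,\lambda>0$. We write $x_\perp=(x_1,x_2,0)$, and $R_\vartheta$
for the rotation by the angle $\vartheta$ about $e_3$.

A {\em rotating equilibrium} is a pair $(\br,\bo)$, where $\bo>0$ and $\br\ge0$ is
a continuous compactly supported density with center of mass $0$, such that
\[
 \bh+\bPhi-\tfrac12\bo^2|x_\perp|^2\quad\mbox{is locally constant on }
 \Omega=\{\br>0\}. \tag{1.7}
\]
Here $\bh=\frac{\gamma}{\gamma-1}\br^{\gamma-1}$ is the enthalpy and
$\bPhi=\Phi[\br]$. Such a pair gives the solution $\rho=\br(R_{-\bo t}x)$,
$u=\bo e_3\times x$. Put $w=\br^{2-\gamma}/\gamma$,
$\bar I=\int\br|x_\perp|^2$, and, for functions $\varrho$ on $\Omega$ with
$\int\varrho^2/w<\infty$,
\[
 \cQ(\varrho)=\int_\Omega\frac{\varrho^2}{w}+\int_\Omega\varrho\,\Phi[\varrho]
 +\frac{\bo^2}{\bar I}\Big(\int_\Omega\varrho|x_\perp|^2\Big)^2. \tag{1.8}
\]
This is the second variation of the energy at fixed angular momentum. We make the
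following assumptions:

\medskip
(A1) Either $\Omega$ is connected, or it has two components $\Omega_1,\Omega_2$
whose closures are strictly separated by a plane.

(A2) $\nabla(\bPhi-\frac12\bo^2|x_\perp|^2)\ne0$ on $\partial\Omega$.

(A3) If $\varrho$ has integral zero on each component of $\Omega$ and
$\int\varrho x=0$, then $\cQ(\varrho)>0$ unless $\varrho$ is a multiple of
$(e_3\times x)\cdot\nabla\br$.
\medskip

\noindent Assumption (A2) is the physical vacuum condition, and (A3) is secular
stability.

It is a classical principle in the theory of equilibrium figures that a viscous
body near a secularly stable state settles into rigid rotation. For a binary this
is tidal locking, which Darwin \cite{Dar} and Hut \cite{Hut} studied through
energy and angular momentum. Solonnikov \cite{Sol} justified the principle for an
incompressible liquid with surface tension. Bambusi and Haus \cite{BH} treated the
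synchronous orbit of a viscoelastic sphere around a point mass.

For gases, rotating equilibria were constructed in \cite{AB,Li}, and equilibria
with several components in \cite{Mc,CPD}. The nonlinear stability theorems of Luo
and Smoller \cite{LS} and of Jang and Seok \cite{JS} concern inviscid gases. They
assume that a solution exists, and they do not give convergence. For
(1.1)--(1.5), Luo, Xin and Zeng \cite{LXZ} proved asymptotic stability of
non-rotating stars under spherically symmetric perturbations, and left general
three-dimensional motions as a further problem. Cheng, Lin and Wang \cite{CLW}
extended this to general equations of state, again in spherical symmetry, which
excludes rotation. Without symmetry, Gui, Wang and Wang \cite{GWW} obtained local
solutions of the vacuum free boundary problem for the compressible Navier--Stokes
equations. We have found no global existence theorem near a rotating gaseous star
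or a binary in the literature. Our purpose is to prove one, together with
convergence.

To state it we need some notation. By Lemma 2.1 below, $\partial\Omega$ is smooth.
Fix finitely many smooth vector fields which generate, over
$C^\infty(\overline\Omega)$, all smooth fields tangent to $\partial\Omega$. We
write $Z$ for any of them, and $Z^\kappa$ for a product of $|\kappa|$ of them.
With $\|\cdot\|$ the norm of $L^2(\Omega)$, let
\[
 |f|_k=\sum_{|\kappa|\le k}|Z^\kappa f|,\quad \|f\|_k=\big\||f|_k\big\|,\quad
 \|f\|_{1,k}=\|f\|_k+\|\nabla f\|_k,\quad
 [f]=\|f\|_\infty+\big\||\nabla f|_6\big\|_\infty .
\]
Put $\beta=(\gamma-1)/(6\gamma)$ and fix an integer $N\ge1+27/\beta$. We describe
a solution by bi-Lipschitz maps $\mathbf x(t,\cdot):\Omega\to\Omega(t)$ with
\[
 \mathbf x_t=u(t,\mathbf x),\qquad \rho(t,\mathbf x)\det\nabla\mathbf x=\br,\qquad
 \mathbf x(0,\cdot)=\eta_0 .
\]
In particular each star keeps the mass it has in the equilibrium. The solution is
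called {\em strong} if, on bounded time intervals, $\|\mathbf x_t\|_{H^1}$ is
bounded and $\|\mathbf x_t\|_{1,N}+[\mathbf x_t]+\|\sqrt{\br}\,\mathbf x_{tt}\|$
is square integrable. After a Galilean transformation and a rotation, both close
to the identity for small perturbations, we may assume
\[
 \int\rho_0x=\int\rho_0u_0=0,\qquad\int\rho_0\,x\times u_0=\ell e_3. \tag{1.9}
\]

\begin{claim}{Theorem 1.1}
Let $\gamma>1$ and let $(\br,\bo)$ be a rotating equilibrium satisfying
$(A1)$--$(A3)$. There are $\eps_0,C>0$ such that, if $(1.9)$ holds and
\[
 \eps:=\|\eta_0-{\rm id}\|_{1,N}+[\eta_0-{\rm id}]
 +\|u_0\circ\eta_0-\bo e_3\times{\rm id}\|_{1,N}\le\eps_0, \tag{1.10}
\]
then $(1.1)$--$(1.5)$ has a unique strong solution for all $t\ge0$. In
$\Omega(t)$ the function $\rho^{\gamma-1}$ is comparable to the distance to
$\partial\Omega(t)$, uniformly in $t$. There are an angle $\vartheta(t)$ and a
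rotating equilibrium $(\rho_\infty,\omega_\infty)$, with
$\|\rho_\infty^{\gamma-1}-\br^{\gamma-1}\|_\infty+|\omega_\infty-\bo|\le
C\eps^{\beta/4}$, such that
\begin{align}
 &\|\rho(t,R_{\vartheta(t)}\cdot)^{\gamma-1}-\rho_\infty^{\gamma-1}\|_{L^\infty(\mathbb R^3)}
 +{\rm dist}\big(\partial\Omega(t),R_{\vartheta(t)}\partial\{\rho_\infty>0\}\big)\notag\\
 &\qquad+\|u-\omega_\infty e_3\times x\|_{H^1(\Omega(t))}+|\vartheta'(t)-\omega_\infty|
 \le C\eps^{\beta/4}(1+t)^{-\beta},\tag{1.11}
\end{align}
where ${\rm dist}$ is the Hausdorff distance. Moreover, for every $p<2-1/\gamma$,
\[
 \|u-\vartheta'(t)e_3\times x\|_{H^1(\Omega(t))}^2\le C_p(1+t)^{-p}. \tag{1.12}
\]
\end{claim}

\begin{claim}{Theorem 1.2}
Let $4/3<\gamma<2$ and $M_1,M_2>0$. For every sufficiently large $l$ there is a
rotating equilibrium satisfying $(A1)$--$(A3)$ which consists of two stars of
masses $M_1$ and $M_2$ whose centers of mass are at distance $l$.
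\end{claim}

For these binaries, (1.10) allows a slightly eccentric orbit, tilted and
asynchronous spins, and internal oscillations. By (1.11), both stars end up in one
and the same rigid rotation. The constants depend on the equilibrium, and we have
not tried to optimize $\beta$ or $N$.

Our starting point is the method of Wu and Cui \cite{WC}, based on \cite{Cui}, for
a free boundary Stokes model of tumor growth. They identify the kernel of the
linearized operator with the tangent space of a group orbit, and remove it by the
invariance of the equation. Here the group consists of the rigid motions and of
all relabelings of particles that preserve $\br\,dy$. Three difficulties arise.

First, the group has infinite dimension and acts with a loss of derivatives. We
therefore use only its infinitesimal form, and take the total force, in place of
the displacement, as an unknown. Invariance shows that the force almost
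annihilates the kernel (Lemma 2.3). In this way the limiting equilibrium never has
to be known in advance.

Second, viscosity does not see a rigid motion of one star relative to the other.
We show by unique continuation of the gravitational field, together with (A3),
that every such motion raises tides (Lemma 3.3). The scheme of excluding motions
without dissipation is the one used in \cite{BH}.

Third, the relaxation rate vanishes at the vacuum, so a spectral gap is not
available. We interpolate between decay of a low norm and a bound for a high norm,
as Guo and Tice \cite{GT} do. We use conormal derivatives in Lagrangian
coordinates as in \cite{GWW}, and we control the normal derivative by an ordinary
differential equation along particle paths, as in the radial analysis of
\cite{LXZ}.

Section 2 reduces the problem to an equation on a fixed domain. Section 3 treats
its linearization. The two theorems are proved in Sections 4 and 5.

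\section{Reduction of the problem}

In Sections 2--4 we assume (A1)--(A3). We put $\alpha=1/(\gamma-1)$ and
$\bP=\br^\gamma$. Constants implied by $\lesssim$ never depend on time or on
$\eps$. Let $d$ be a smooth positive function in $\Omega$ which equals the
distance to $\partial\Omega$ in a collar
$\{d<d_0\}\simeq(0,d_0)\times\partial\Omega$. The first assertion of the next
lemma justifies this definition.

\begin{claim}{Lemma 2.1}
The boundary $\partial\Omega$ is smooth. The function $\bh/d$ has a positive lower
bound, and $Z^\kappa(\bh/d)$ is Lipschitz continuous for every $\kappa$.
\end{claim}

\begin{pf}
Extend $\bh$ across the boundary of each component by (1.7). By (A2), $\Omega$ is
locally the set $\{\bh>0\}$, and $\nabla\bh\ne0$ on $\partial\Omega$. We have
$\Delta\bh=2\bo^2-c\bh_+^\alpha$, so $\bh\in C^{2,\varsigma}$ for
$0<\varsigma<\min(\alpha,1)$. Near a point where, say, $\partial_3\bh\ne0$, use
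the hodograph transformation $x_3=\psi(x_1,x_2,\tau)$, $\tau=\bh(x)$, of
\cite{KN}. Then $\psi\in C^{2,\varsigma}$ solves an elliptic equation
$a_{ij}(\nabla\psi)\partial_{ij}\psi=2\bo^2-c\tau_+^\alpha$ with smooth $a_{ij}$.
The right side does not depend on $x_1,x_2$. Difference quotients and Schauder
estimates show that all derivatives of $\psi$ in $x_1,x_2$ are in
$C^{2,\varsigma}$. So $\partial\Omega$ is smooth.

Suppose that $Z^\kappa\bh\in C^{2,\varsigma}$ near $\overline\Omega$ for
$|\kappa|<k$. For $|\kappa|\le k$ the function $Z^\kappa\bh$ is then
$C^{1,\varsigma}$ and vanishes on $\partial\Omega$. Hence $Z^\kappa\bh/\bh$ and
$Z^\kappa\bh_+^\alpha$ are $C^\varsigma$. So is $[\Delta,Z^\kappa]\bh$, and
therefore $Z^\kappa\bh\in C^{2,\varsigma}$. By induction $Z^\kappa\bh/d\in C^1$
for all $\kappa$, which proves the lemma.
\end{pf}

Thus $w\approx d^{\alpha-1}$, $\br\approx d^\alpha$ and $\bP\approx d^{\alpha+1}$.
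Integration by parts along $Z$ gives no boundary terms, so the
Gagliardo--Nirenberg and Moser inequalities hold in their conormal form (see
\cite{MR}). For $j,|\kappa|\le k$,
\begin{gather}
 \big\||f|_j\big\|_{L^{2k/j}}\lesssim\|f\|_\infty^{1-j/k}\|f\|_k^{j/k},\qquad
 \|f\|_j\lesssim\|f\|^{1-j/k}\|f\|_k^{j/k},\tag{2.1}\\
 \begin{gathered}
 \|fg\|_k\lesssim\|f\|_\infty\|g\|_k+\|f\|_k\|g\|_\infty,\\
 \|[Z^\kappa,f]g\|\lesssim\big\||f|_1\big\|_\infty\|g\|_{k-1}+\|f\|_k\|g\|_\infty,
 \end{gathered}\tag{2.2}
\end{gather}
and $\|\Psi(f)\|_k\lesssim1+\|f\|_k$ for smooth $\Psi$ and bounded $f$. Rescaling
$d$ in each dyadic layer of the collar and using the ordinary Sobolev
inequalities, we also get, for $b\ge0$ and $\theta=(j+2)/k\le1$,
\[
 |g|_j\lesssim d^{-1/2-b\theta}\|g\|^{1-\theta}\|d^bg\|_k^\theta,\qquad
 \|d^{1/2}fg\|_k\lesssim\|f\|_k\|g\|_k. \tag{2.3}
\]
Hardy's inequality (see \cite{Kuf}) gives, with a locally constant $c=c(f)$,
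\[
 \int d^\sigma|f-c|^2\lesssim\int d^{\sigma+2}|\nabla f|^2\qquad(\sigma>-1).\tag{2.4}
\]

We next introduce spaces of velocities and forces. Let
$\X=H^1(\Omega;\mathbb R^3)$, and let $\|\cdot\|_*$ be the norm of its dual
$\X^*$. For a matrix field $T\in L^2$ we define $\dv T\in\X^*$ by
$\la\dv T,\varphi\ra=-\int T:\nabla\varphi$. With this convention, equations in
$\X^*$ contain the natural boundary condition. For $0\le s<1/2$ let $\Y_s$ consist
of the elements $f=\dv(\bP T)+\br b$ of $\X^*$ with
\[
 \|f\|_{\Y_s}=\inf\big(\|d^{-s}T\|+\|d^{-s}b\|\big)<\infty ,
\]
and put $\Y=\Y_0$. Let $\HH=L^2(\Omega;w\,dy)$, with scalar product
$(\cdot,\cdot)_w$, and let $\V=dL^2+H^1$. By (2.4), $\V\subset\HH$, and the
embedding $H^1\subset\HH$ is compact. The operator
\[
 \cD\varphi=-w^{-1}\dv(\br\varphi)=-(\gamma-1)\bh\dv\varphi-\varphi\cdot\nabla\bh
\]
is bounded from $\X$ to $\V$. Its kernel $\K$ consists of the infinitesimal
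relabelings. For $u\in\V$ we regard $\br\nabla u$ as an element of $\Y$, writing
$\br\nabla(da)=\nabla(\br da)-da\nabla\br$. Let $\chi_\epsilon=\chi(d/\epsilon)$
vanish for $d<\epsilon$ and equal $1$ for $d>2\epsilon$. Since
$\bP|\nabla\chi_\epsilon|\lesssim\br$, we have for $f\in\Y$, $u\in\V$,
$\varphi\in\X$
\[
 \la f,\varphi\ra=\lim_{\epsilon\to0}\la f,\chi_\epsilon\varphi\ra,\qquad
 \la\br\nabla u,\varphi\ra=(u,\cD\varphi)_w. \tag{2.5}
\]

On forces we use $\hat Z=\br Z\br^{-1}=Z-\alpha Z\bh/\bh$, defined by duality,
and we put $\|f\|_{*,k}=\sum_{|\kappa|\le k}\|\hat Z^\kappa f\|_*$. By Lemma 2.1,
all conormal derivatives of $Z\bh/\bh$ are multipliers on $H^1$. Commuting
$\hat Z$ with $\dv$ therefore gives, for $k\ge1$ and $|\kappa|\le k$,
\begin{gather}
 \|\hat Z^\kappa\dv T-\dv Z^\kappa T\|_*+
 \|\hat Z^\kappa\dv(\bP T)-\dv(\bP Z^\kappa T)\|_\Y\lesssim\|T\|_{k-1},\tag{2.6}\\
 \|\dv T+b\|_{*,k}\lesssim\|T\|_k+\|b\|_{k-1},\qquad
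 \|z-\dv\nabla z\|_{*,k}\approx\|z\|_{1,k}.\tag{2.7}
\end{gather}
The last relation follows by induction from
$\|z-\dv\nabla z\|_*=\|z\|_\X$, using difference quotients along the flow of $Z$.

Put $n=\nabla d$, $\partial_n=n\cdot\nabla$ and $T_j=\partial_j-n_j\partial_n$.
The fields $T_j$ and $d\partial_j$ are tangent to $\partial\Omega$. Let $\jmath$
be the Jacobian of the collar coordinates. In the collar,
$\dv T=\jmath^{-1}\partial_n(\jmath Tn)+\dv_\tau T$, where $\dv_\tau$ is a first
order operator in the $T_j$. Let $\cI f=\jmath^{-1}\int_0^d\jmath f$, the integral
being taken along the normal from the boundary. If $\dv T=f$ in $\X^*$ and
$T,\dv_\tau T,f\in L^2$, then
\[
 Tn=\cI(f-\dv_\tau T);\qquad\mbox{also}\quad|\cI f|_k\lesssim\int_0^d|f|_k .\tag{2.8}
\]

We now pass to a rotating frame. Write $\mathbf x=R_{\vartheta(t)}\eta$, where
\[
 \vartheta(0)=0,\qquad\vartheta'=\omega=\ell/I,\qquad
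 I=\int\br|\mathbf x_\perp|^2=\int\br|\eta_\perp|^2 .
\]
Put $\xi=\eta-{\rm id}$, $v=\eta_t$, $J=\det\nabla\eta$ and
$\cof\nabla\eta=J(\nabla\eta)^{-T}$. Then
$u(t,\mathbf x)=R_\vartheta(v+\omega e_3\times\eta)$ and
$\omega'=-2\omega I^{-1}\int\br\,\eta_\perp\cdot v$. The problem (1.1)--(1.4)
becomes the following equation in $\X^*$:
\begin{gather}
 \br(v_t+C_\eta v)+F=\dv\Sigma,\qquad
 C_\eta v=2\omega e_3\times v+\omega'e_3\times\eta,\tag{2.9}\\
 F=\dv(\bP J^{-\gamma}\cof\nabla\eta)+\br\big(G(\eta)-\omega^2\eta_\perp\big).\tag{2.10}
\end{gather}
Here $\Sigma=S(\nabla v(\nabla\eta)^{-1})\cof\nabla\eta=\mathbb A(\nabla\eta)\nabla v$
with $\mathbb A$ smooth and symmetric, and
\[
 G(\eta)(y)=\int\br(y')\,\mathbf k(\eta(y)-\eta(y'))\,dy',\qquad \mathbf k(x)=x/|x|^3 .
\]
We denote by $z\in\X$ the solution of $z-\dv\nabla z=F$. Piola's identity gives
\[
 (\nabla\eta)^TF=\br\nabla Q,\qquad
 Q=\bh J^{1-\gamma}+\Phi[\rho]\circ\mathbf x-\tfrac12\omega^2|\eta_\perp|^2.\tag{2.11}
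\]
In particular $F=0$ for $(\eta,\omega)=({\rm id},\bo)$. Differentiating (2.10), we
obtain, with a smooth $\mathbb B$,
\[
 F_t=\dv\big(\bP\,\mathbb B(\nabla\eta)\nabla v\big)
 +\br\big(G'(\eta)v-\omega^2v_\perp-2\omega\omega'\eta_\perp\big).\tag{2.12}
\]
In the collar let $\cN=(\cof\nabla\eta)n$. This vector depends on $\eta$ only
through the $T_j\eta$, and these span its orthogonal complement. Since
$(\partial_nv\otimes n)(\nabla\eta)^{-1}=J^{-1}\partial_nv\otimes\cN$,
\[
 \Sigma n=J^{-1}\Big(\mu|\cN|^2\partial_nv+\big(\lambda+\tfrac\mu3\big)
 (\cN\cdot\partial_nv)\cN\Big)+\cdots,\qquad J_t=\cN\cdot\partial_nv+\cdots.\tag{2.13}
\]
The omitted terms are linear in the $T_jv$, with coefficients smooth in
$(y,\nabla\eta)$.

Fix $\delta_0>0$ so small that, for $[\xi]\le2\delta_0$, the map $\eta$ is
bi-Lipschitz and Korn's inequality
$\|v\|_\X^2\lesssim\int\mathbb A(\nabla\eta)\nabla v:\nabla v+\|\sqrt{\br}v\|^2$
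holds. We assume $[\xi]\le2\delta_0$ in the next two lemmas.

\begin{claim}{Lemma 2.2}
We have $|G(\eta)|_6\lesssim1$ and $\|G(\eta)\|_N\lesssim\|\eta\|_{1,N}$. For
$|\kappa|\le N$,
\begin{gather}
 \|G'(\eta)v\|\lesssim\|v\|_\X,\qquad
 \|G'(\eta)v-G'({\rm id})v\|\lesssim[\xi]\|v\|_\X,\tag{2.14}\\
 \|Z^\kappa G'(\eta)v-G'(\eta)Z^\kappa v\|\lesssim\|v\|_{1,N-1}+[v]\|\eta\|_{1,N},\tag{2.15}\\
 |G'(\eta)v|_6\lesssim\sum_{|\kappa'|\le6}\|Z^{\kappa'}v\|_{C^{1/4}}.\tag{2.16}
\end{gather}
\end{claim}

\begin{pf}
Write $f^\sharp=f(y)-f(y')$, so that
$G'(\eta)v=\int\br\,\nabla\mathbf k(\eta^\sharp)v^\sharp dy'$. Move $y$ and $y'$
simultaneously along the flow of $Z$ and differentiate. This shows that
$Z^\kappa G'(\eta)v$ is $G'(\eta)Z^\kappa v$ plus terms bounded by
\[
 \int\frac{|(Z^{\kappa_0}v)^\sharp|}{|y-y'|}\prod_{i=1}^j
 \frac{|(Z^{\kappa_i}\eta)^\sharp|}{|y-y'|}\,\frac{dy'}{|y-y'|^2}.
\]
Here $j\ge0$, $|\kappa_0|<|\kappa|$, $|\kappa_i|\ge1$ for $i\ge1$, and
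$\sum_i|\kappa_i|\le|\kappa|$. This gives (2.16). By extension to $\mathbb R^3$,
the norm of $f^\sharp/|y-y'|$ in $L^q(|y-y'|^{-2}dydy')$ is bounded by
$C\|f\|_{W^{1,q}}$. Since $\int|y-y'|^{-2}dy'\lesssim1$, this gives (2.14). It
also gives (2.15), by H\"older's inequality and (2.1), applied to $(v,\nabla v)$
and $(Z\eta,\nabla Z\eta)$ with
$k=|\kappa_0|+\sum_{i\ge1}(|\kappa_i|-1)\le N-1$. Finally
$G(\eta)=-\frac12G'(\eta)\eta$ by homogeneity, which gives the bounds for $G$.
\end{pf}

It follows that $|F|\lesssim\br$, that
$\|F\|_{*,N}+\|F\|_{N-1}+\|Q\|_N\lesssim\|\eta\|_{1,N}$, and that
$\hat Z^\kappa F\in\Y$ and $Z^\kappa Q\in\V$ for $|\kappa|\le N$. The next lemma
contains what we need from the action of the symmetry group.

\begin{claim}{Lemma 2.3}
A strong solution satisfying $(1.9)$ has the following properties.

$(i)$ $\int\br v=0$, $\;e_3\cdot\int\br\,\eta\times v=0$, and
$\;\omega e_3\times\int\br\,\eta\times v+\int\eta\times F=0$.

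$(ii)$ If $\varphi\in\X$ and $\cD\varphi\in dL^2$, then $\varphi\cdot n=0$ on
$\partial\Omega$, $\|\varphi\cdot\nabla\xi\|_\X\lesssim[\xi]\|\varphi\|_\X$, and
$\la F,\varphi\cdot\nabla\eta\ra=(Q,\cD\varphi)_w$.

$(iii)$ If $\varphi\in\K$ and $|\kappa|\le N$, then
\[
 |\la\hat Z^\kappa F,\varphi\ra|\lesssim
 \big([\xi]\|z\|_{1,N}+\|z\|_{1,N-1}+[z]\|\xi\|_{1,N}\big)\|\varphi\|_\X .
\]
\end{claim}

\begin{pf}
$(i)$ Pressure, viscosity and self-gravity exert no total force or torque. Hence
$\int\br\eta=0$ and $\int\br\,\eta\times(v+\omega e_3\times\eta)=\ell e_3$ for all
$t$, and
\[
 \int\eta\times F=-\omega^2e_3\times\int\br\,\eta_3\eta
 =\omega^2e_3\times\int\br\,\eta\times(e_3\times\eta).\tag{2.17}
\]
Now take the scalar and vector products of the angular momentum with $e_3$.

$(ii)$ The function $\varphi\cdot\nabla\bh$ lies in $H^1\cap dL^2$, so its trace
vanishes. We write
$\varphi\cdot\nabla\xi=\varphi_jT_j\xi+(\varphi\cdot n)\partial_n\xi$. The function
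$T_j\xi$ is Lipschitz. Since $|d\nabla\partial_n\xi|\lesssim[\xi]$, Hardy's
inequality shows that $\partial_n\xi$ is a multiplier on $H^1_0$ with norm
$\lesssim[\xi]$. This gives the estimate. The identity follows from (2.11) and
(2.5).

$(iii)$ Let $L_Zf=\hat Zf+(\nabla Z)^Tf$. For scalar $f,g$ we have
$L_Z(f\nabla g)=(\hat Zf)\nabla g+f\nabla Zg$. By (2.11), in $\Omega$,
\[
 \br\nabla Z^\kappa Q=L_Z^\kappa F+L_Z^\kappa F'+L_Z^\kappa(f\nabla d),\qquad
 F_j'=F\cdot T_j\xi,\quad f=F\cdot\partial_n\xi .
\]
We test with $\chi_\epsilon\varphi$ and let $\epsilon\to0$. By (2.5) the left side
tends to $0$. On the right,
$\|L_Z^\kappa F-\hat Z^\kappa F\|_*\lesssim\|z\|_{1,N-1}$.

For $b=T_j\xi$ we have $\|b\|_{W^{1,\infty}}\lesssim[\xi]$ and
$\|b\|_N+\|\nabla b\|_{N-1}\lesssim\|\xi\|_{1,N}$. We use the rule
$b\cdot\dv T=\dv(T^Tb)-T:\nabla b$ together with (2.2), (2.6) and (2.7). Applied to
(2.10), it shows that $L_Z^\kappa F'\in\Y$, so (2.5) applies. Applied to
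$F=z-\dv\nabla z$, it gives
\[
 \|F'\|_{*,N}\lesssim[\xi]\|z\|_{1,N}+[z]\|\xi\|_{1,N}.
\]

The last term is a sum of terms $(\hat Z^{\kappa'}f)\nabla Z^{\kappa''}d$. As
$Z^{\kappa''}d$ vanishes on $\partial\Omega$, we have
$\varphi\cdot\nabla Z^{\kappa''}d\in H^1_0$ by $(ii)$. So it suffices to estimate
$\hat Z^{\kappa'}f$ in the dual $H^{-1}$ of $H^1_0$. The multiplier property,
Hardy's inequality and (2.2) give
\begin{align*}
 \|\hat Z^{\kappa'}f\|_{H^{-1}}
 &\lesssim[\xi]\|F\|_{*,N}+\|d\,[\hat Z^{\kappa'},\partial_n\xi]F\|\\
 &\lesssim[\xi]\big(\|z\|_{1,N}+\|dF\|_{N-1}\big)+\|dF\|_\infty\|\xi\|_{1,N}.
\end{align*}
Since $dF=dz-d\Delta z$, we have $\|dF\|_{N-1}\lesssim\|z\|_{1,N}$ and
$\|dF\|_\infty\lesssim[z]$.
\end{pf}

\begin{claim}{Lemma 2.4}
For every $M$ there is $T>0$ with the following property. If
$[\eta_0-{\rm id}]\le\delta_0$ and $v_0=u_0\circ\eta_0$ satisfy
$\|\eta_0\|_{1,N}+\|v_0\|_\X+\|\sqrt{\br}\,|v_0|_N\|\le M$, then there is a unique
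strong solution on $[0,T]$.
\end{claim}

\begin{pf}
We work in the fixed frame, where the equation is (2.9) with $\omega=0$. Let
$\tilde v$ belong to the set defined by
$\int_0^T(\|\tilde v\|_{1,N}+[\tilde v])^2\le M_1^2$, where $T\le1$ and
$\sqrt TM_1\le\delta_0$. Put $\eta=\eta_0+\int_0^t\tilde v$ and solve the linear
problem
\[
 \br v_t-\dv(\mathbb A(\nabla\eta)\nabla v)=-F(\eta),\qquad v(0)=v_0 .
\]
The bounds in the next two paragraphs depend only on $M$.

We have $\int_0^T\|\partial_t\mathbb A\|_\infty\lesssim1$ and $|F|\lesssim\br$.
Galerkin's method, with the test functions $v$ and $v_t$, gives a unique solution
with $v\in L^\infty\X$ and $\sqrt{\br}v_t\in L^2L^2$. If a function $\zeta$ solves
such an equation with right side $f$, and if $f,\hat Zf\in L^2\X^*$ and
$\sqrt{\br}Z\zeta(0)\in L^2$, then difference quotients along the flow of $Z$ give
$Z\zeta\in L^2\X$. Since $|\mathbb A|_6\lesssim1$, induction gives
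$\|v\|_{1,6}\in L^2(0,T)$.

The equation now gives $\|d\br v_t\|_5\in L^2(0,T)$. By (2.3),
$|\br v_t|+|\Sigma|_1+|\nabla v|_1$ is bounded by $d^{-9/10}$ times a function in
$L^2(0,T)$. Integration along normals and (2.8) bound $v$, $T_jv$ and $\Sigma n$ in
$L^2L^\infty$. By (2.13), $\nabla v\in L^2L^\infty$. With (2.2) we can now continue
the induction to $\|v\|_{1,N}\in L^2(0,T)$. Repeating the integration along
normals with six more derivatives, we get $[v]\in L^2(0,T)$.

We take for $M_1$ the resulting bound, so that $\tilde v\mapsto v$ maps our set
into itself. The set is closed in $L^2\X$. By the energy estimate and (2.14), two
solutions satisfy
\[
 \|v_1-v_2\|_{L^2\X}\lesssim(1+M_1)\|\eta_1-\eta_2\|_{L^\infty\X}
 \le(1+M_1)\sqrt T\|\tilde v_1-\tilde v_2\|_{L^2\X}.
\]
For small $T$ this gives existence. The same estimate on short intervals gives
uniqueness.
\end{pf}

\section{Linearization of $F$}

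Let $\cL v$ and $\bar Cv$ be the right side of (2.12) and $C_\eta v$, evaluated at
$(\eta,\omega)=({\rm id},\bo)$. The operator $\cL$ is bounded from $\X$ to $\Y$. A
displacement $v$ changes the Eulerian density by $w\cD v$ to first order.
Differentiating (2.11) and using (1.7), we find
\[
 \cL v=\br\nabla\cA\cD v,\qquad
 \cA u=u+\Phi[wu]+\frac{\bo^2}{\bar I}\big(u,|y_\perp|^2\big)_w|y_\perp|^2.\tag{3.1}
\]
The operator $\cA$ is self-adjoint on $\HH$, and $(\cA u,u)_w=\cQ(wu)$. Since
$wu\in(H^1)^*$, the operator $\cA-1$ is bounded from $\HH$ to $H^1$, hence compact
on $\HH$. By (1.7), $\cA u_*=0$ for $u_*=\cD(e_3\times y)$.

We study the linear system
\[
 \br(v_t+\bar Cv)-\dv S(\nabla v)+F=f,\qquad F_t=\cL v+g,\tag{3.2}
\]
in which $v$ and $F$ are independent unknowns. The failure of the linearized
identities of Lemma 2.3 is measured by the seminorm
\begin{align}
 \Gamma(v,F)={}&\sup_{\varphi\in\K,\ \|\varphi\|_\X\le1}|\la F,\varphi\ra|
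 +\Big|\int\br v\Big|+\Big|e_3\cdot\int\br\,y\times v\Big|\notag\\
 &+\Big|\bo e_3\times\int\br\,y\times v+\int y\times F\Big|.\tag{3.3}
\end{align}
Here $e_i\cdot\int y\times F$ means $\la F,e_i\times y\ra$. Our first task is to
invert $\cL$ transversally to the group orbit.

\begin{claim}{Lemma 3.1}
There are bounded linear operators $\cB:\V\to\X$ and $\cR:\Y\to\V$ such that
$\cD\cB u-u$ is locally constant and
\[
 (\cR f,u)_w=\la f,\cB u\ra\qquad(f\in\Y,\ u\in\V).\tag{3.4}
\]
For $0\le s<1/2$ and $\tau\ge1$,
\[
 \|\cR f\|_\HH^2\le C_s\big(\tau\|f\|_*^2+\tau^{-1-2s/(\alpha+1)}\|f\|_{\Y_s}^2\big).\tag{3.5}
\]
\end{claim}

\begin{pf}
Choose a smooth metric $\mathsf g$ on $\overline\Omega$ which is the product
metric in the collar, and put $A=\sqrt{\det\mathsf g}\,\mathsf g^{-1}$. Let
$\mathbb W$ be the Hilbert space of functions with
$d^{\alpha/2}\nabla\psi\in L^2$, modulo locally constant functions, with scalar
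product $\mathsf a(\psi,\zeta)=\int d^\alpha A\nabla\psi\cdot\nabla\zeta$.
Functions in $C^\infty(\overline\Omega)$ are dense in it \cite{Kuf}, and its
elements belong to $\HH$ by (2.4).

{\em Step 1.} Define $\cT b\in\mathbb W$ by
$\mathsf a(\cT b,\zeta)=\int d^\alpha b\cdot\nabla\zeta$. We claim that
\[
 \|d^{-s}\nabla\cT b\|\le C_s\|d^{-s}b\|\qquad(0\le s<1/2).\tag{3.6}
\]
Let $U_i=\{2^{-i}\le d<2^{1-i}\}$, $b_j=b1_{U_j}$ and $\psi_j=\cT b_j$. The energy
estimate gives
$\|\nabla\psi_j\|_{L^2(U_i)}\lesssim2^{(i-j)\alpha/2}\|b_j\|$ for all $i$. For
$d<\min(2^{-j},d_0)$, expand $\psi_j$ in eigenfunctions of the Laplacian of
$\partial\Omega$. Each coefficient solves $(d^\alpha c')'=k^2d^\alpha c$, with
$d^\alpha c'\to0$ as $d\to0$. It is therefore a multiple of the regular solution,
a power series in $d$ with nonnegative coefficients. So the integral of
$|\nabla\psi_j|_{\mathsf g}^2$ over $\{d\}\times\partial\Omega$ is nondecreasing in
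$d$ in this range. Hence
$\|\nabla\psi_j\|_{L^2(U_i)}\lesssim2^{(j-i)/2}\|b_j\|$ for $i\ge j$. Schur's test
gives (3.6). In particular, if
$|\mathsf a(\psi,\zeta)|\le M\|d^\alpha\nabla\zeta\|$ for all $\zeta$, then
$\|\nabla\psi\|\lesssim M$.

{\em Step 2.} We let $\cB$ vanish on locally constant functions. For $u\in\V$
orthogonal to them in $\HH$, define $\psi\in\mathbb W$ by
$\mathsf a(\psi,\zeta)=(u,\zeta)_w$, and put
$\cB u=\br^{-1}d^\alpha A\nabla\psi$. Then $\cD\cB u=u$. We must bound
$\nabla\psi$ in $H^1$ by $\|u\|_\V$.

Write $u=da_1+u_1$ with $u_1\in H^1$, and put
$b=-\alpha^{-1}d^{1-\alpha}wu_1n$. Integration by parts gives
\[
 (u,\zeta)_w=\int d^\alpha(b\cdot\nabla\zeta+a\zeta),\qquad
 \|b\|_{H^1}+\|a\|\lesssim\|u\|_\V .
\]
By (2.4) and Step 1, $\|\nabla\psi\|\lesssim\|u\|_\V$. Let $\Xi_h$ be the flow of
$Z$. We have $d\circ\Xi_h=(1+O(h))d$, $\|b\circ\Xi_h-b\|\lesssim|h|\|b\|_{H^1}$ and
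$\|d^\alpha(\zeta\circ\Xi_{-h}-\zeta)\|\lesssim|h|\|d^\alpha\nabla\zeta\|$. Testing
with $\zeta\circ\Xi_{-h}$ and changing variables therefore gives
\[
 |\mathsf a(\psi\circ\Xi_h-\psi,\zeta)|\lesssim|h|\,\|u\|_\V\|d^\alpha\nabla\zeta\|.
\]
By Step 1, $\|\nabla Z\psi\|\lesssim\|u\|_\V$. Finally $V=A\nabla\psi-b$ satisfies
$V\cdot n=-d^{-\alpha}\cI\big(d^\alpha(a+\dv_\tau V)\big)$ by (2.8). Hardy's
inequality bounds $V\cdot n/d$, and then $\partial_n(V\cdot n)$, in $L^2$. This
bounds the remaining derivative $\partial_n^2\psi$.

{\em Step 3.} Interior elliptic estimates on Whitney balls give
$\|d^{\alpha+1+s}\nabla^2\psi\|\lesssim\|d^{1+s}wu\|+\|d^{\alpha+s}\nabla\psi\|$.
Consequently
\[
 |\la f,\cB u\ra|\lesssim\|f\|_{\Y_s}\big(\|d^{1+s}wu\|+\|d^{\alpha+s}\nabla\psi\|\big).
\]
By the Hahn--Banach theorem there are $a',b'$ with
$\|d^{-s}a'\|+\|d^{-s}b'\|\lesssim\|f\|_{\Y_s}$ and
\[
 \la f,\cB u\ra=(da',u)_w+\int d^\alpha b'\cdot\nabla\psi=(da'+\cT b',u)_w .
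\]
We put $\cR f=da'+\cT b'$, normalized to be orthogonal to locally constant
functions. Then (3.4) holds and determines $\cR f$, and $\cR$ is bounded by (3.6).

Taking $u\in dL^2$ in (3.4) gives $\|\br\cR f\|\lesssim\|f\|_*$. So, for
$h<d_0/2$, the region $d>h$ contributes at most $Ch^{-\alpha-1}\|f\|_*^2$ to
$\|\cR f\|_\HH^2$. In the region $d<h$ we apply Hardy's inequality
\[
 \int_{d<h}d^{\alpha-1}\zeta^2\lesssim\int_{h<d<2h}d^{\alpha-1}\zeta^2
 +\int_{d<2h}d^{\alpha+1}|\nabla\zeta|^2
\]
to $\zeta=\cT b'=\cR f-da'$. With (3.6) this gives
$\|\cR f\|_\HH^2\le C_s(h^{-\alpha-1}\|f\|_*^2+h^{\alpha+1+2s}\|f\|_{\Y_s}^2)$.
Taking $h=\frac14d_0\tau^{-1/(\alpha+1)}$ we obtain (3.5).
\end{pf}

Let $\HH_1$ be the orthogonal complement in $\HH$ of the locally constant
functions, $y_1,y_2,y_3$ and $u_*$. Let $P_1$ be the orthogonal projection onto
$\HH_1$. By (A3) and compactness, $P_1\cA$ is coercive on $\HH_1$. The operator
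$\cC=(P_1\cA|_{\HH_1})^{-1}P_1$ is self-adjoint and nonnegative on $\HH$. It is
also bounded on $\V$, because
\[
 \cC-1=-(\cA-1)\cC+(1-P_1)(\cA\cC-1)
\]
maps $\HH$ into $H^1$. Hence $\cK=\cB\cC\cR$ is bounded from $\Y$ to $\X$. The form
$\la f,\cK g\ra=(\cR f,\cC\cR g)_w$ is symmetric and nonnegative.

\begin{claim}{Lemma 3.2}
For $v\in\X$ and $F\in\X^*$ we have
$|\la F,\cK\cL v-v\ra|\lesssim\Gamma(v,F)(\|v\|_\X+\|F\|_*)$.
\end{claim}

\begin{pf}
The function $\cD v$ is orthogonal to locally constant functions, and
$(\cD v,y_i)_w=\int\br v_i$. So we can write $v=v^\circ+a+ce_3\times y$ with
$\cD v^\circ\in\HH_1$, $a=\int\br v/\int\br$ and $|c|\lesssim\|v\|_\X$. By (2.5)
and (3.4), $\cR(\br\nabla u)-u$ is locally constant. Hence
$\cK\cL v=\cB\cC\cA\cD v=\cB\cD v^\circ+\cK\cL a$, that is,
\[
 \cK\cL v-v=(\cB\cD v^\circ-v^\circ)+(\cK\cL a-a)-ce_3\times y .
\]
The first term lies in $\K$. The second has norm $\lesssim|a|\lesssim\Gamma$. For
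the third, $|\la F,e_3\times y\ra|\le\Gamma$.
\end{pf}

Let $\mathbb M$ be the space of fields which have the form $a+b\times y$ on each
component of $\Omega$. These are the velocities that dissipate no energy.

\begin{claim}{Lemma 3.3}
Let $m\in H^1(0,1;\mathbb M)$ and $F\in H^1(0,1;\X^*)$ solve $(3.2)$ with $v=m$,
$f=g=0$ and $\Gamma(m,F)=0$. Then $m=0$.
\end{claim}

\begin{pf}
We have $F=-\br(m_t+\bar Cm)$. So $F/\br$ is piecewise affine, and hence so is
$\cL m/\br=F_t/\br$. By (3.1), $\cA\cD m$ is a polynomial on each component.

Suppose first that there are two components. Let $\br_j=\br1_{\Omega_j}$ have mass
$M_j$, center of mass $a_j$ and potential $\bPhi_j$. By (1.7),
$\bo^2M_2a_{2\perp}=\int\br_2\nabla\bPhi_1$. This is nonzero by (A1), so $a_2$ is
not on the axis.

Fix $t$. Let $m_j$ be the rigid field on $\mathbb R^3$ which equals $m$ on
$\Omega_j$, and let $\zeta=m_1-m_2$. We have
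$\Phi[m_j\cdot\nabla\br_j]=m_j\cdot\nabla\bPhi_j$. By (1.7), $\cA\cD m$ therefore
differs on $\Omega_1$ from $\zeta\cdot\nabla\bPhi_2$ by a polynomial. Thus
$\zeta\cdot\nabla\bPhi_2$ is a polynomial on $\Omega_1$. It is harmonic outside
$\overline\Omega_2$ and tends to zero at infinity. By (A1) and analytic
continuation, it vanishes on $\Omega_1$ and near infinity. In the same way
$\zeta\cdot\nabla\bPhi_1=0$ on $\Omega_2$.

Consider $\varrho=-\zeta\cdot\nabla\br_2$. Its potential vanishes near infinity,
so $\varrho$ is orthogonal to all harmonic polynomials. In particular
$\int\varrho=0$ and $M_2\zeta(a_2)=\int\varrho y=0$. Since $\zeta\cdot y$ is linear
in $y$,
\[
 \int\varrho|y_\perp|^2=\frac23\int\varrho|y|^2=\frac43\int\br_2\,\zeta\cdot y
 =\frac43M_2\,\zeta(a_2)\cdot a_2=0 .
\]
It follows that on $\Omega_2$
\[
 \cA(\varrho/w)=-\zeta\cdot\nabla(\bh+\bPhi_2)
 =\zeta\cdot\nabla\bPhi_1-\bo^2\zeta\cdot y_\perp=-\bo^2\zeta\cdot y_\perp .
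\]
This is a harmonic polynomial, so $\cQ(\varrho)=0$. By (A3), $\varrho/w$ is a
multiple of $u_*$. Then $\cA(\varrho/w)=0$, so $\zeta\cdot y_\perp\equiv0$ and
$\zeta=ce_3+c'e_3\times y$. As $\zeta(a_2)=0$ and $a_2$ is not on the axis,
$\zeta=0$.

Thus in both cases of (A1), $m$ is a single rigid field. The identity (2.17) at
the equilibrium gives $\int\br y_3y_\perp=0$. The second and third terms of (3.3)
then give $m=b(t)\times y$ with $b_3=0$, and $\bar Cm=2\bo y_3b$. Since $F$
annihilates $\K$, the field $F/\br=-b'\times y-2\bo y_3b$ has zero curl. This
means $b'=-\bo e_3\times b$, so $F=-\bo\br(y_3b+(b\cdot y)e_3)$. The vector in the
last term of (3.3) is therefore
\[
 \bo\int\br\big(|y|^2e_3\times b-y_3\,y\times b\big)=\bo\bar I\,e_3\times b .
\]
It vanishes, so $b=0$.
\end{pf}

For a solution of (3.2) we put
\begin{gather*}
 E=\|\sqrt{\br}v\|^2+\la F,\cK F\ra+\|F\|_*^2,\qquad D=\|v\|_\X+\|F\|_*,\\
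 \Theta=\|f\|_*+\|g\|_\Y+\Gamma(v,F).
\end{gather*}

\begin{claim}{Lemma 3.4}
Let $v\in L^2(0,T;\X)$ and $F\in H^1(0,T;\Y)$ solve $(3.2)$, with
$\Theta\in L^2(0,T)$. Let $\phi(t)=(T_0+t)^p$, where $T_0\ge1$ and $0\le p\le2$.
Then, with a constant independent of $T,T_0,p$,
\[
 \phi(T)E(T)+\int_0^T\phi D^2\lesssim\phi(0)E(0)+\int_0^T(\phi'E+\phi\Theta^2).\tag{3.7}
\]
\end{claim}

\begin{pf}
Let $V=\int S(\nabla v):\nabla v$. We first show that on every time interval of
length one
\[
 \int\|v\|_\X^2\lesssim\int(V+\Theta^2).\tag{3.8}
\]
We use the compactness--uniqueness argument of control theory. If (3.8) fails,
there are solutions on $(0,1)$ with $\int\|v_k\|_\X^2=1$ and
$\int(V_k+\Theta_k^2)\to0$. Let $m_k$ be the projection of $v_k$ onto $\mathbb M$
in $L^2(\br\,dy)$. By Korn's inequality, $v_k-m_k\to0$ in $L^2\X$. The second
equation bounds $\partial_tF_k$ in $L^2\X^*$. The first equation, integrated
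against a bump function in $t$, bounds an average of $F_k$. So $F_k$ is bounded in
$H^1(0,1;\X^*)$, and then $m_k$ is bounded in $H^1(0,1;\mathbb M)$. Along a
subsequence, $v_k\to m\ne0$ in $L^2\X$ and $F_k\to F$ weakly. The limit
contradicts Lemma 3.3.

Next, $|\int\br\bar Cv\cdot v|\lesssim\Gamma\|v\|_\X$. We test the first equation
with $v$ and add
$\frac12\frac d{dt}\la F,\cK F\ra=\la F,\cK\cL v+\cK g\ra$. By Lemma 3.2,
\[
 \frac d{dt}\big(\|\sqrt{\br}v\|^2+\la F,\cK F\ra\big)+2V\le CD\Theta .
\]
Let $z-\dv\nabla z=F$. Then $\la F,z\ra=\|F\|_*^2$ and
$\|z_t\|_\X=\|F_t\|_*\lesssim\|v\|_\X+\Theta$. Testing the first equation with $z$
gives
\[
 \frac d{dt}\Big(\int\br v\cdot z+\|F\|_*^2\Big)+\frac12\|F\|_*^2
 \le C(\|v\|_\X^2+\Theta^2).
\]
Add a small fixed multiple of this inequality to the preceding one. The quantity
under the derivative is then comparable to $E$. Multiply by $\phi$ and integrate.
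If $T\ge1$, then (3.8) gives
$\int_0^T\phi\|v\|_\X^2\lesssim\int_0^T\phi(V+\Theta^2)$, because $\phi$ changes by
a factor at most $4$ on unit intervals. This proves (3.7). If $T<1$ we use instead
$\|v\|_\X^2\lesssim V+E$ and Gronwall's inequality.
\end{pf}

\section{The proof of Theorem 1.1}

For a strong solution we put
\[
 D_k=\|v\|_{1,k}+\|z\|_{1,k},\qquad D_*=D_0+\|\sqrt{\br}v_t\|,\qquad
 \Lambda=[v]+[z].
\]
By (2.3) and (2.8), applied to $\dv\nabla z=z-F$, we have
$[z]\lesssim\|\eta\|_{1,N}$. So all these quantities are locally square
integrable in time. In Lemmas 4.1--4.3 we assume that the solution exists on
$[0,T]$, that $\eps\le\delta$, and that
\[
 \sup_{y\in\Omega}\int_0^T(|v|+|\nabla v|_6)\,dt\le\delta,\qquad
 \sup_{0\le t\le T}(1+t)\int_t^T\Lambda^2\le\delta^2.\tag{4.1}
\]
The constant $\delta\le\delta_0/3$ will be fixed in Lemmas 4.1 and 4.2. Note that
$[\xi]\le3\delta$ and $|\omega-\bo|\lesssim\delta$.

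\begin{claim}{Lemma 4.1}If $\delta$ is small enough, then for $t\le T$ and $0<p<2-1/\gamma$
\[
 D_0(t)^2+\int_0^TD_*^2\lesssim\eps^2,\qquad
 (1+t)^pD_0(t)^2+\int_0^T(1+s)^pD_*^2\,ds\le C_p.\tag{4.2}
\]
\end{claim}

\begin{pf}
By (2.9), (2.12) and (2.14), the pair $(v,F)$ solves (3.2) with
$\|f\|_*+\|g\|_\Y\lesssim\delta\|v\|_\X$. For $\varphi\in\K$, Lemma 2.3 $(ii)$
gives $\la F,\varphi\ra=-\la F,\varphi\cdot\nabla\xi\ra$. With Lemma 2.3 $(i)$ we
get $\Gamma\lesssim\delta D_0$. Thus $\Theta\lesssim\delta D_0$, and this term can
be absorbed in (3.7). Also $E(0)\lesssim\eps^2$. The choice $\phi=1$ gives
$E+\int D_0^2\lesssim\eps^2$.

Given $p<2-1/\gamma=1+1/(\alpha+1)$, choose $s<1/2$ with
$p<1+2s/(\alpha+1)$. By (2.10), $\|F\|_{\Y_s}\le C_s$, because $d^{-s}\in L^2$.
We use (3.5) with $\tau=(T_0+t)/T_0$ and obtain
\[
 \phi'E\le C_sT_0^{-1}\phi D_0^2+C(s,T_0)(1+t)^{p-2-2s/(\alpha+1)} .
\]
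For large $T_0$ the first term is absorbed in (3.7). The second is integrable.
Hence $\phi E+\int\phi D_0^2\le C_p$.

Finally we test (2.9) with $v_t$, which is justified by the Galerkin argument of
Lemma 2.4. Since $\|F_t\|_*\lesssim\|v\|_\X$, we get, in integrated form,
\[
 \frac d{dt}\Big(\int\Sigma:\nabla v+2\la F,v\ra\Big)+\|\sqrt{\br}v_t\|^2
 \le C(1+\Lambda)\|v\|_\X^2 .
\]
Multiply by $\phi$. By (4.1),
$\int\phi\Lambda\|v\|_\X^2\le\delta\sup(\sqrt\phi\|v\|_\X)(\int\phi D_0^2)^{1/2}$.
Korn's inequality and the bounds above now give (4.2).
\end{pf}

\begin{claim}{Lemma 4.2}
If $\delta$ is fixed small enough, then for $t\le T$
\[
 \|\sqrt{\br}\,|v(t)|_N\|^2+\int_0^TD_N^2\lesssim1,\qquad
 \|\eta(t)\|_{1,N}\lesssim(1+t)^{1/2}.
\]
\end{claim}

\begin{pf}
For $|\kappa|\le N$, apply $\hat Z^\kappa$ to (2.9) and (2.12). The pair
$(Z^\kappa v,\hat Z^\kappa F)$ solves (3.2) and has the regularity required in
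Lemma 3.4. We claim that its source satisfies
\[
 \Theta\lesssim\delta D_N+D_{N-1}+\Lambda\|\eta\|_{1,N}.
\]
Indeed, replacing $\mathbb A,\mathbb B,G',\omega$ by their equilibrium values in
the terms containing $Z^\kappa v$ costs $C\delta D_N$. The commutators are covered
by (2.2), (2.6) and (2.15). The terms containing $\omega'$, and their linear
counterparts, are bounded by $C(\|v\|\|\eta\|_N+\|v\|_N)$. The first term of
$\Gamma$ is covered by Lemma 2.3 $(iii)$. The other terms of $\Gamma$ are
$\lesssim D_{N-1}$, as one derivative can be moved onto the test function.

By (2.1), $D_{N-1}\le\delta D_N+C_\delta D_0$. Next,
$\|\eta(t)\|_{1,N}\lesssim1+\int_0^tD_N$. The weighted Hardy inequality \cite{Mu}
and (4.1) give
\[
 \int_0^T\Lambda^2\Big(\int_0^tD_N\Big)^2dt
 \le4\sup_t\Big(t\int_t^T\Lambda^2\Big)\int_0^TD_N^2\le4\delta^2\int_0^TD_N^2 .
\]
Hence $\int\Theta^2\lesssim\delta^2\int D_N^2+C_\delta$. The initial energies are
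$\lesssim1$. We sum (3.7) over $\kappa$, with $\phi=1$, use (2.7), and absorb the
term $\delta^2\int D_N^2$. This gives the first estimate. The second follows by
the Cauchy--Schwarz inequality.
\end{pf}

From now on $\delta$ is fixed, and $\eps_1=\eps^{\beta/4}$.

\begin{claim}{Lemma 4.3}
There is a function $r(t)\ge D_*(t)$ such that
\[
 |v|+d^{3/4}|\nabla v|\lesssim r,\qquad
 \int_0^T(1+t)^{1+2\beta}r^2\,dt\lesssim\eps_1^2.\tag{4.3}
\]
Moreover, $(4.1)$ holds with $C\eps_1$ in place of $\delta$.
\end{claim}

\begin{pf}
{\em Step 1. Interpolation.} Take $\varphi=\cB(\bh a)$ in Lemma 2.3 $(ii)$, where
$a\in L^2$ and $\br a$ has integral zero on each component. We get
$|\int\br aQ|\lesssim\|F\|_*\|a\|$. So there is a bounded locally constant
function $c=c(t)$ with
\[
 \|\br(Q-c)\|\lesssim D_0.\tag{4.4}
\]
Let $g$ be a component of one of
\[
 v,\quad\nabla v,\quad z,\quad\nabla z,\quad\Sigma,\quad\br(v_t+C_\eta v),\quad
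 \br(Q-c),\quad\partial_t(J^{-\gamma}\cof\nabla\eta),
\]
or such a component multiplied by a component of $T_j\eta$ or $\nabla T_j\eta$.
Then
\[
 \|g\|\lesssim D_*,\qquad
 \|d^2g\|_{N-1}\lesssim W:=D_*+(1+t)(1+\|v\|_{1,N}).
\]
The second bound follows from Lemma 4.2, from at most two uses of the product
estimate in (2.3), and from $\br(v_t+C_\eta v)=\dv\Sigma-F$. Put
$\theta=9/(N-1)\le\beta/3$ and $r=D_*^{1-\theta}W^\theta$. By (2.3),
\[
 |g|_7\lesssim d^{-3/4}r.\tag{4.5}
\]
Since $1+5\beta<2-1/\gamma$, H\"older's inequality between the two bounds in (4.2)
gives $\int(1+t)^{1+4\beta}D_*^2\lesssim\eps^\beta$. Also
$\int(1+t)^{-4}W^2\lesssim1$. As $(1+4\beta)(1-\theta)-4\theta\ge1+2\beta$,
H\"older's inequality gives the integral bound in (4.3). In particular
\[
 \int_t^Tr\lesssim\eps_1(1+t)^{-\beta}.\tag{4.6}
\]

In the rest of this proof, $f=O(r)$ means $|f|_6\lesssim r$. Since $d^{-3/4}$ is
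integrable along normals, (4.5) shows that $v,z,T_jv,T_jz$ are $O(r)$. It also
shows that $\|Z^\kappa v\|_{C^{1/4}}\lesssim r$ for $|\kappa|\le6$, so
$G'(\eta)v=O(r)$ by (2.16). Outside the collar $\nabla v$ and $\nabla z$ are
$O(r)$. It remains to estimate $\partial_nv$ and $\partial_nz$ in the collar.

{\em Step 2. The normal derivatives.} Let $\Pi=\cI F$ and
$q=\Pi\cdot\cN/|\cN|^2$. By (2.8), (2.9) and (4.5),
\[
 \Sigma n=\Pi+O(r),\qquad\partial_nz=-\Pi+O(r).
\]
Multiplying (2.9) by the Lipschitz function $T_j\eta$ and using (2.11), we get
\[
 \dv(\Sigma^TT_j\eta)=\Sigma:\nabla T_j\eta+\br T_j(Q-c)
 +\br(v_t+C_\eta v)\cdot T_j\eta .
\]
Again (2.8) and (4.5) apply, and they give $\Sigma n\cdot T_j\eta=O(r)$. Hence
both $\Sigma n$ and $\Pi$ equal $q\cN+O(r)$. With $\nu=\lambda+4\mu/3$, formula
(2.13) now gives
\[
 \partial_nv=\frac{Jq}{\nu|\cN|^2}\cN+O(r),\qquad\partial_nz=-q\cN+O(r),\qquad
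 J_t=\frac{Jq}\nu+O(r).\tag{4.7}
\]

{\em Step 3. The equation for $q$.} By (2.8) and (2.10),
\[
 \Pi=\bP J^{-\gamma}\cN+\cI\Big(\dv_\tau(\bP J^{-\gamma}\cof\nabla\eta)
 +\br\big(G(\eta)-\omega^2\eta_\perp\big)\Big).
\]
This expression vanishes at the equilibrium, so $|\Pi(0)/\bP|_6\lesssim\eps$ by
(1.10), (2.3) and (2.16). We have $\cN_t=O(r)$ and
$\int_0^d(d^{-3/4}\bP+\br)\lesssim\bP$. Differentiating in time and using (4.5),
we therefore find
\[
 \partial_t(\Pi/\bP)=-\gamma J^{-\gamma-1}J_t\,\cN+O(r).
\]
By (4.1) and (4.6), $|\Pi/\bP|_6\lesssim1$. Together with (4.7), this shows that
$\sigma=q/\bP$ satisfies
\[
 \sigma_t+\gamma\nu^{-1}J^{-\gamma}\bP\sigma=O(r),\qquad|\sigma(0)|_6\lesssim\eps .
\]
For $|\kappa|\le6$, the function $Z^\kappa\sigma$ solves the same equation with a
right side bounded by $C(r+\bP|\sigma|_{|\kappa|-1})$. Duhamel's formula and
induction on $|\kappa|$ give, for some $c_0>0$,
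\[
 |q(t)|_6\lesssim\eps\bP e^{-c_0\bP t}+\int_0^t\bP e^{-c_0\bP(t-s)}r(s)\,ds.\tag{4.8}
\]
Integrating in $t$ at a fixed point, we get
$\int_0^T|q|_6\,dt\lesssim\eps+\int_0^Tr\lesssim\eps_1$. By (4.7), this is the
required improvement of the first bound in (4.1).

For the second we use $\bP e^{-c_0\bP t}\lesssim(1+t)^{-1}$ in (4.8), and obtain
\[
 \Lambda(t)\lesssim\frac{\eps_1}{1+t}+r(t)+r_1(t),\qquad
 r_1(t)=\int_{t/2}^t\frac{r(s)}{1+t-s}\,ds .
\]
Up to a constant, $(1+t)^{1/2}r_1$ is bounded by the convolution of
$(1+t)^{1/2+\beta}r$ with the integrable function $(1+t)^{-1-\beta}$. Hence
$\int_0^T(1+t)(r^2+r_1^2)\lesssim\eps_1^2$ by (4.3), and so
$(1+t)\int_t^T\Lambda^2\lesssim\eps_1^2$.
\end{pf}

{\bf Proof of Theorem 1.1}:\ \ By Lemma 2.4 a solution exists for a short time.
The left sides of (4.1) are continuous in $T$ and vanish at $T=0$. By Lemma 4.3,
if $\eps_0$ is small, (4.1) implies the same bounds with $\delta/2$. As long as
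(4.1) holds, $[\xi]\le\delta_0$, and by Lemmas 4.1 and 4.2 the other quantities in
Lemma 2.4 are bounded on bounded intervals. The problem is invariant under
rotations, so Lemma 2.4 continues the solution. It therefore exists and satisfies
(4.1) for all time, and it is unique. Since $\eta$ is uniformly bi-Lipschitz and
$\rho(t,\mathbf x)=\br/J$, the function $\rho^{\gamma-1}$ is comparable to the
distance to the boundary. Estimate (1.12) follows from (4.2).

By (4.3) and (4.6), $\eta(t)$ converges to a bi-Lipschitz map $\eta_\infty$, and
$\omega(t)$ to some $\omega_\infty$, with
\[
 |\eta(t)-\eta_\infty|+d^{3/4}|\nabla\eta(t)-\nabla\eta_\infty|
 +|\omega(t)-\omega_\infty|\lesssim\eps_1(1+t)^{-\beta}.\tag{4.9}
\]
Define $\rho_\infty$ by $\rho_\infty(\eta_\infty)J_\infty=\br$, and let it be zero
outside $\eta_\infty(\Omega)$. By (4.2) and (4.4), the limit of $Q$ is locally
constant. This is (1.7) for $(\rho_\infty,\omega_\infty)$, which is thus a
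rotating equilibrium. In particular $\rho_\infty^{\gamma-1}$ is Lipschitz on
$\mathbb R^3$, with a uniform constant.

Extend $\xi(t)$ and $\xi_\infty$ to $\mathbb R^3$ by a linear operator bounded on
$L^\infty$ and on $W^{1,\infty}$. Then $\eta(t)$ and $\eta_\infty$ are
homeomorphisms of $\mathbb R^3$. For every $y$,
\[
 \big|\rho(t,R_\vartheta\eta(t,y))^{\gamma-1}-\rho_\infty(\eta(t,y))^{\gamma-1}\big|
 \lesssim1_\Omega\,d\,|J-J_\infty|+|\eta-\eta_\infty| .
\]
Also $\|v\|_\X\lesssim\eps^{1/2}(1+t)^{-1/4}$ by (4.2). With (4.9) these bounds
give (1.11). The same comparison, with $({\rm id},\bo)$ in place of
$(\eta(t),\omega(t))$, bounds the distance from $(\rho_\infty,\omega_\infty)$ to
$(\br,\bo)$. \quad$\Box$

\section{The proof of Theorem 1.2}

Let $4/3<\gamma<2$. The function $\rho^*(h)=((\gamma-1)h_+/\gamma)^\alpha$ is then
$C^1$. For each mass there is a non-rotating radial equilibrium, the Lane--Emden
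star $\rho^0=\rho^*(U)$. It has compact support, and $U=c-\Phi[\rho^0]$ satisfies
$U'(r)<0$ for $r=|x|>0$ (see \cite{LXZ}). We use the following known fact (see
\cite{LZ}), and recall its proof.

\begin{claim}{Lemma 5.1}
Let $w^0=(\rho^*)'(U)$. If $\int\varrho=0$ and $\int\varrho x=0$, then
\[
 \cQ_0(\varrho):=\int\frac{\varrho^2}{w^0}+\int\varrho\,\Phi[\varrho]
 \ge c\int\frac{\varrho^2}{w^0},\qquad c>0 .
\]
\end{claim}

\begin{pf}
By compactness it suffices to prove $\cQ_0(\varrho)>0$ for $\varrho\ne0$. On
spherical harmonics of degree $k$, the operator $u\mapsto-\Phi[w^0u]$ has the
kernel $\frac{4\pi}{2k+1}\min(r,r')^k/\max(r,r')^{k+1}$. It is positive and
strictly decreasing in $k$. For $k=1$, the positive function $-U'$ is an
eigenfunction with eigenvalue $1$. By the Perron--Frobenius theorem this is the
largest eigenvalue and it is simple, while for $k\ge2$ all eigenvalues are less
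than $1$. So on the non-radial part $\cQ_0\ge0$, with equality only for
$\varrho=b\cdot\nabla\rho^0$. The condition $\int\varrho x=0$ excludes this case.

A radial $\varrho$ of integral zero has the form $-\dv(\rho^0\varphi(r)x)$. For
$\varphi$ smooth and compactly supported, integration by parts gives, with
$P=(\rho^0)^\gamma$,
\[
 \cQ_0(\varrho)=\int\big(\gamma Pr^2\varphi'^2+(3\gamma-4)r|P'|\varphi^2\big)dx .
\]
By density and Fatou's lemma, the last term is a lower bound for every such
$\varrho$.
\end{pf}

{\bf Proof of Theorem 1.2}:\ \ {\em Step 1. Construction.} We use a perturbation
argument of the same kind as in \cite{CPD}. Let $U_1,U_2$ describe the
Lane--Emden stars of masses $M_1,M_2$, and let $B$ be an open ball centered at $0$
containing both supports. Put
\[
 M=M_1+M_2,\qquad M_r=\frac{M_1M_2}M,\qquad a_1=-\frac{M_2}Mle_1,\qquad
 a_2=\frac{M_1}Mle_1 .
\]
For $u_j\in C^1(\overline B)$ near $U_j$ and even in $x_2$ and in $x_3$, let
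$\rho_j=\rho^*(u_j)1_B$. Define $\bo>0$ by
\[
 \bo^2M_rl=\int\rho_2(x)\,\partial_1\Phi[\rho_1](x+le_1)\,dx.\tag{5.1}
\]
For $\{j,k\}=\{1,2\}$ we look for $u_j$ and $c_j,\tau_j\in\mathbb R$ with
$\int\rho_j=M_j$, $\int\rho_jx_1=0$ and
\[
 u_j+\Phi[\rho_j]-c_j+\tau_jx_1
 =-\Phi[\rho_k](x+a_j-a_k)+\tfrac12\bo^2|(x+a_j)_\perp|^2\quad\mbox{in }B.\tag{5.2}
\]
The right side and its derivative with respect to $(u_1,u_2)$ are $O(1/l)$. For
$l=\infty$ the system decouples and has the solution $u_j=U_j$, $\tau_j=0$.

The linearization at this solution is Fredholm of index zero. An element of its
kernel satisfies $u+\Phi[w^0u]-c+\tau x_1=0$ and $\int w^0u=0$, $\int w^0ux=0$.
Testing with $\partial_1\rho^0$ gives $\tau=0$. Testing with $w^0u$ gives $w^0u=0$
by Lemma 5.1. Then $u=c$ on $B$, so $u=c=0$. By the implicit function theorem the
system has a solution for all large $l$, and $u_j\to U_j$ in $C^1$ as
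$l\to\infty$.

Differentiate (5.2) in $x_1$ and integrate against $\rho_j$. The left side gives
$\tau_jM_j$, and the right side gives zero by (5.1). So $\tau_j=0$, and
$\br=\br_1+\br_2$, with $\br_j=\rho_j(\cdot-a_j)$, is a rotating equilibrium. The
$C^1$ convergence gives (A1) and (A2). Moreover
\[
 \bo^2=Ml^{-3}(1+o(1)),\qquad\bar I=M_rl^2(1+o(1)).
\]

{\em Step 2. Verification of $(A3)$.} Let $\varrho$ be as in (A3). Put
$b_j=M_j^{-1}\int_{\Omega_j}\varrho x$ and $b=b_2-b_1$. Then $b_1=-M_2b/M$ and
$b_2=M_1b/M$. The function $(e_3\times x)\cdot\nabla\br$ has $b=-le_2$, and adding
a multiple of it does not change $\cQ$. So we may assume $b\cdot e_2=0$, and we
must show that $\cQ(\varrho)>0$ for $\varrho\ne0$. Write
\[
 \varrho=\varrho^b+\varrho',\qquad
 \varrho^b=-b_1\cdot\nabla\br_1-b_2\cdot\nabla\br_2,\qquad
 \varkappa^2=\int\varrho'^2/w .
\]

On each star $\varrho'$ has zero mass and zero first moments. In the variable
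$\varrho'/\sqrt w\in L^2(B)$, the form of Lemma 5.1 and its constraints depend
continuously on $\sqrt w\in C(\overline B)$. The interaction between the stars is
$O(\varkappa^2/l)$, and the last term of (1.8) is nonnegative. Hence
$\cQ(\varrho')\ge c\varkappa^2$ with $c>0$ independent of large $l$.

By (1.7), on $\Omega_j$ we have
\[
 \varrho^b/w+\Phi[\varrho^b]=g_j:=(b_j-b_k)\cdot\nabla\bPhi_k-\bo^2b_j\cdot x_\perp,
 \qquad|\nabla g_j|\lesssim l^{-3}|b|.\tag{5.3}
\]
Furthermore,
\[
 \int\br_1\nabla^2\bPhi_2=\int\br_2\nabla^2\bPhi_1
 =M_r\bo^2\big({\rm I}-3e_1\otimes e_1+o(1)\big),\qquad
 \int\varrho^b|x_\perp|^2=2M_rl\,b\cdot e_1 .
\]
The first two terms of $\cQ(\varrho^b)$ add up to
$\sum_j\int\br_j\,b_j\cdot\nabla g_j$. Therefore
\[
 \cQ(\varrho^b)=M_r\bo^2\Big(|b|^2-3(b\cdot e_1)^2-|b_\perp|^2+4(b\cdot e_1)^2
 +o(|b|^2)\Big)=M_r\bo^2|b|^2(1+o(1)).
\]
Finally, the vanishing moments of $\varrho'$ and (5.3) give
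$|\int_{\Omega_j}\varrho'g_j|\lesssim l^{-3}|b|\varkappa$ and
$|\int\varrho'|x_\perp|^2|\lesssim\varkappa$. So the mixed term in $\cQ$ is
$O(l^{-3}|b|\varkappa)$, and
\[
 \cQ(\varrho)\ge c\varkappa^2+cl^{-3}|b|^2-Cl^{-3}|b|\varkappa .
\]
For large $l$ this is positive unless $\varrho=0$. \quad$\Box$

\end{document}
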